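\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{nothing}[thm]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\hh}{\widehat h}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\van}{van}
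\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Higher cohomology of divisors that are not nef}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

In this paper we show that the higher cohomology of the multiples of a big divisor decides whether that divisor is nef, and bounds how far from nef it can be.

Consider a Cartier divisor $L$ on an irreducible projective variety $X$ of dimension $d\ge1$. Following K\"uronya \cite{Kur}, one measures the growth of its cohomology by the numbers
\[
\hh^i(L)\ =\ \limsup_{m\to\infty}\frac{h^i\big(X,\OO_X(mL)\big)}{m^d/d!}.
\]
Thus $\hh^0(L)$ is the volume $\vol(L)$, and $\hh^i(L)=0$ for $i>0$ when $L$ is nef. De Fernex, K\"uronya and Lazarsfeld \cite{dFKL} proved a converse over $\C$: if $A$ is very ample, and if $\hh^i(L-tA)=0$ for all $i>0$ and all small $t\ge0$, then $L$ is ample. Murayama \cite{Mur} extended their criterion to arbitrary fields, and the toric case is treated in \cite{HKP}.

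These results require vanishing for a whole family of perturbations of $L$. Some such precaution is needed, since $\OO(-1,0)$ on $\PP^1\times\PP^1$ is not nef although all of its $\hh^i$ are zero. Our first result is that the perturbation can be removed as soon as either the volume or the top self-intersection of $L$ is non-zero.

\begin{theoremalpha}\label{A}
Let $X$ be defined over an algebraically closed field of any characteristic. Assume that $L$ is big or that $(L^d)\ne0$. Then $L$ is nef if and only if
\[
\hh^i(L)=0\quad\text{for all } i>0.
\]
Over $\C$, if such an $L$ is not nef then there is a constant $c>0$ with $\sum_{i>0}h^i(X,\OO_X(mL))\ge c\,m^d$ for every sufficiently large $m$.
\end{theoremalpha}

\noindent Since $((L-tA)^d)$ is a non-zero polynomial in $t$, this contains the criterion of \cite{dFKL}. It also gives a converse to the Kawamata--Viehweg vanishing theorem (Remark \ref{KV}). On a surface the statement can be read off from the Zariski decomposition. In higher dimensions it appears to be new.

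The theorem has a quantitative form, which holds in every cohomological degree. Over $\C$ the $\hh^i$ extend to continuous functions on $N^1(X)_\R$ \cite{Kur}. Recall that a divisor is \emph{$q$-ample} if twisting by its large multiples kills the cohomology of any given coherent sheaf in degrees $>q$. Totaro \cite{Tot} showed that this condition defines an open cone $\Amp_q\subseteq N^1(X)_\R$. The closure of $\Amp_0$ is the nef cone.

\begin{theoremalpha}\label{B}
Let $X$ be a complex projective variety, and fix a norm on $N^1(X)_\R$. There is a constant $c>0$ such that
\[
\sum_{i>q}\hh^i(\xi)\ \ge\ c\cdot\vol(\xi)\cdot\left(\frac{\dist(\xi,\Amp_q)}{\|\xi\|}\right)^{d}
\]
for all $0\le q<d$ and all non-zero $\xi\in N^1(X)_\R$. In particular, if $\xi$ is big then
\[
\max\big\{\,i \mid \hh^i(\xi)\ne0\,\big\}\ =\ \min\big\{\,q\mid \xi\in\overline{\Amp}_q\,\big\}.
\]
\end{theoremalpha}

\noindent Neither the exponent of the volume nor that of the distance can be lowered. Totaro \cite[\S11]{Tot} asked whether the vanishing of the $\hh^i$, $i>q$, on a neighborhood of a class forces it to be $q$-ample; for toric varieties see \cite{BOP}. Theorem \ref{B} shows that on the big cone the values at a single point already determine whether that point lies in $\overline{\Amp}_q$.

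If the failure of nefness is measured by orders of vanishing, one gets an inequality with no unspecified constant.

\begin{theoremalpha}\label{C}
Let $L$ be a big divisor on a projective variety $X$ over an algebraically closed field, and let $v$ be a divisorial valuation of its function field. Denote by $a$ and $b$ the infimum and the supremum of $v(D)/m$ over all $m\ge1$ and $D\in|mL|$. Then
\[
\sum_{i>0}\hh^i(L)^{1/d}\ \ge\ \frac{a}{2b-a}\cdot\vol(L)^{1/d}.
\]
\end{theoremalpha}

\noindent For each rational value of $a/b$ in $(0,1)$, the factor $a/(2b-a)$ is the best one that is valid in all dimensions.

For an arbitrary non-ample divisor, the method makes the main theorem of \cite{dFKL} precise. It identifies the cohomological degree, the order of growth in $t$, and the range of $t$.

\begin{theoremalpha}\label{D}
Let $A$ be very ample on a complex projective variety $X$. Suppose that $L$ is not ample, and let $q\ge1$ be the least integer such that $L$ is $q$-ample. There is a constant $c=c(L,A)>0$ such that for every small rational $t>0$,
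\[
h^q\big(X,\OO_X(m(L-tA))\big)\ \ge\ c\cdot t^d\,m^d
\]
for all sufficiently large $m$ with $mt\in\Z$. Moreover there are at most $d-1$ real numbers $t>0$ for which $\hh^i(L-tA)=0$ for all $i>0$.
\end{theoremalpha}

\noindent Both the exponent of $t$ and the number $d-1$ are optimal. A positive answer to Totaro's question is a by-product of Theorem \ref{D}.

The proofs study the sections that annihilate cohomology. The starting point is a piece of linear algebra: if
\[
h^i\big((m+k)L\big)\ <\ h^0(kL),
\]
then the square of some non-zero section of $kL$ annihilates $H^i(mL)$. When $L$ is big one can multiply together such squares, one for each $i>q$, to obtain a section of small degree that annihilates $H^i(mL+nA)$ for all $i>q$ and all $n\ge0$. For $q=0$ this section lies in the base ideal of a multiple of $L$, which gives Theorem \ref{C}. In general we differentiate it. On a smooth variety its derivatives still annihilate the same groups, and they have no common zero. This forces the groups to vanish after a small twist, and a descent argument handles the singular case.

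Section 1 constructs the annihilating sections and proves Theorem \ref{C}. Section 2 converts annihilation into vanishing. Theorems \ref{A} and \ref{B} are proved in Section 3, and Section 4 contains Theorem \ref{D} and the examples.

\setcounter{section}{-1}
\section{Conventions and background}

\begin{nothing}\label{conv}
The ground field $\Bbbk$ is algebraically closed, of any characteristic unless we specify $\Bbbk=\C$. Varieties are integral, and divisors are Cartier. We fix a projective variety $X$ of dimension $d\ge1$ and a very ample divisor $A$ on it. We write $\cF(n)=\cF\otimes\OO_X(nA)$ and $H^i(M)=H^i(X,\OO_X(M))$. A section $s\in H^0(N)$ \emph{kills} $H^i(\cF)$ if the map $H^i(\cF)\to H^i(\cF\otimes\OO_X(N))$ given by $s$ is zero.

The following facts hold in every characteristic. One has $\chi(mL)=(L^d)m^d/d!+O(m^{d-1})$, and $h^i(mL)=O(m^{d-1})$ for $i>0$ if $L$ is nef \cite[VI.2]{Kol}. The limsup defining $\vol(L)$ is a limit \cite[Theorem 10.7]{Cut}. Finally, for a fixed coherent sheaf $\cF$, the twists of $\cF$ by nef line bundles have bounded Castelnuovo--Mumford regularity; this is Fujita's vanishing theorem \cite{Fuj}.
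\end{nothing}

\begin{nothing}\label{inv}
Let $q\ge0$. For a coherent sheaf $\cF$ on a projective scheme with a given very ample line bundle, put
\[
\van_q(\cF)=\min\big\{\,r\ge0\mid H^i(\cF(n))=0\text{ for all } i>q,\ n\ge r\,\big\}.
\]
This is a variant of the partial regularity used in \cite{Tot} and \cite{Lau}. For a divisor $M$ on $X$ we write $\van_q(M)=\van_q(\OO_X(M))$. We denote by $\ann_q(M)$ the least $\ell\ge0$ such that some non-zero section of $\ell A$ kills $H^i(M+nA)$ for all $i>q$ and $n\ge0$. Evidently $\ann_q(M)\le\van_q(M)$.
\end{nothing}

\begin{nothing}\label{tot}
A divisor $L$ is \emph{$q$-ample} if for each coherent $\cF$ one has $H^i(\cF\otimes\OO_X(mL))=0$ for $i>q$ and $m\gg0$. A $\mathbb Q$-divisor is $q$-ample if a positive multiple is so. When $\Bbbk=\C$ we use the following results.
\begin{enumerate}
\item[(i)] The $\hh^i$ define continuous functions on $N^1(X)_\R$, homogeneous of degree $d$ \cite[Theorem 5.1]{Kur}.
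\item[(ii)] A $\mathbb Q$-divisor is $q$-ample if and only if its class lies in a certain open cone $\Amp_q$, and this cone is stable under adding ample classes \cite[Theorem 8.3]{Tot}. By (i), $\hh^i$ vanishes on $\overline{\Amp}_q$ for $i>q$.
\item[(iii)] There is a positive multiple $A'$ of $A$ such that every divisor $N$ with $H^{q+i}(N-(d+i)A')=0$ for all $i\ge1$ is $q$-ample \cite[Theorem 6.3]{Tot}. Hence there is an integer $j_1$, independent of the divisor $M$, such that $M+nA$ is $q$-ample for $n\ge\van_q(M)+j_1$.
\end{enumerate}
\end{nothing}

\begin{nothing}\label{filt}
Let $\cdots\to\cE_1\to\cE_0\to\cG\to0$ be an exact complex of coherent sheaves on a projective scheme of dimension $\le d$. The hypercohomology spectral sequence gives a filtration
\[
0=F_{i-1}\subseteq F_i\subseteq\dots\subseteq F_d=H^i(\cG)
\]
in which $F_i$ is the image of $H^i(\cE_0)$ and $F_p/F_{p-1}$ is a subquotient of $H^p(\cE_{p-i})$. All of this is functorial in the complex.

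Fix a finite linear projection $\pi\colon X\to\PP^d$, so that $\pi^*\OO(1)=\OO_X(A)$. Powers of the irrelevant ideal of a polynomial ring have linear resolutions. Sheafifying and pulling back, we get for every $n\ge0$ an exact complex of vector bundles
\begin{equation}\label{lin}
0\lra\OO_X(-dA)^{\oplus b_d}\lra\cdots\lra\OO_X(-A)^{\oplus b_1}\lra\OO_X^{\oplus b_0}\lra\OO_X(nA)\lra0 .
\end{equation}
The ranks $b_j$ depend on $n$, but they will play no role.
\end{nothing}

\begin{nothing}\label{bdd}
Let $Z$ be a projective scheme of dimension $\le d$ with a very ample $\OO_Z(1)$, and consider a collection of coherent sheaves $\cG$ on $Z$ of bounded regularity. Then there is an integer $j_0\ge0$ such that, for every $\cG$ in the collection and every line bundle $M$ on $Z$:
\begin{enumerate}
\item[(i)] $\van_q(\cG\otimes M)\le\van_q(M)+j_0$;
\item[(ii)] if a section $g$ kills $H^i(M(n))$ for all $i>q$ and $n\ge0$, then $g^d$ kills $H^i(\cG\otimes M(j_0))$ for all $i>q$.
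\end{enumerate}
Indeed, suppose that $\cG$ is $\rho$-regular and $\OO_Z$ is $\rho_0$-regular, with $\rho,\rho_0\ge0$. By Mumford's theorem \cite[1.8.3]{PAG}, the map $H^0(\cG(\rho))\otimes\OO_Z(-\rho)\to\cG$ is surjective, and it is surjective on global sections in all twists $\ge\rho$. So its kernel is $(\rho+\rho_0+1)$-regular. Iterating, we find resolutions $\cE_\bullet\to\cG$ in which $\cE_0,\dots,\cE_d$ are sums of bundles $\OO_Z(-j)$ with $0\le j\le j_0$, where $j_0$ is independent of $\cG$. Both assertions now follow from \ref{filt}, since the filtration there has at most $d$ steps when $i\ge1$.
\end{nothing}

\section{A lemma on annihilators}

In this section we show that if a big divisor has little higher cohomology, then that cohomology is killed by a section of low degree. Everything rests on the following lemma. The first half of its proof is a classical argument about spaces of matrices of bounded rank (cf.\ \cite{Fla}, \cite{Ami}).

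\begin{lem}\label{square}
Let $M$ and $N$ be divisors on $X$ with $h^i(M+N)<h^0(N)$. Then there is a non-zero $f\in H^0(N)$ such that $f^2$ kills $H^i(M)$.
\end{lem}

\begin{proof}
Put $V=H^0(N)$. For $w\in H^i(M)$ consider the map
\[
\mu_w\colon V\lra H^i(M+N),\qquad g\mapsto gw .
\]
Choose $w$ so that the rank $\rho$ of $\mu_w$ is maximal. By hypothesis there is a non-zero $f\in V$ with $fw=0$.

We claim that $fw'\in Vw$ for every $w'\in H^i(M)$. Suppose not, and let $g_1w,\dots,g_\rho w$ be a basis of $Vw$. The vectors
\[
g_1(w+tw'),\ \dots,\ g_\rho(w+tw'),\ fw'
\]
are independent for $t=0$, and hence for general $t\in\Bbbk$. Since $f(w+tw')=t\,fw'$, the map $\mu_{w+tw'}$ then has rank $>\rho$, a contradiction.

So given $w'$ we can write $fw'=gw$ with $g\in V$. Then $f^2w'=fgw=gfw=0$.
\end{proof}

For the rest of the section $L$ is a big divisor. Let $0\le q\le d$. A \emph{$q$-chain from $m$ to $m'$} consists of integers $m=m_d\le m_{d-1}\le\dots\le m_q=m'$ and non-zero sections
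\[
\sigma_p\in H^0\big((m_{p-1}-m_p)L\big)\qquad(q<p\le d)
\]
such that $\sigma_p$ kills $H^p(m_pL-jA)$ for $0\le j\le d$. The \emph{product} of the chain is the non-zero section $\sigma=\sigma_{q+1}\cdots\sigma_d$ of $(m'-m)L$. The next lemma is an instance of the ``ghost'' principle of homological algebra \cite{Kel}.

\begin{lem}\label{chain}
Let $\sigma$ be the product of a $q$-chain from $m$ to $m'$.
\begin{enumerate}
\item[(a)] $\sigma$ kills $H^i(mL+nA)$ for all $i>q$ and $n\ge0$.
\item[(b)] If $q=0$, then $\OO_X(-\dv\sigma)$ is contained in the base ideal of $|m'L|$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Tensor \eqref{lin} by $\OO_X(lL)$. By \ref{filt}, each group $H^i(lL+nA)$ acquires a filtration in which $F_p/F_{p-1}$ is a subquotient of a sum of copies of $H^p(lL-(p-i)A)$, compatibly with multiplication by sections. Hence for $i\le p\le d$ the section $\sigma_p$ maps $F_pH^i(m_pL+nA)$ into $F_{p-1}H^i(m_{p-1}L+nA)$. Applying $\sigma_d,\dots,\sigma_i$ in turn, we pass from the whole group $F_d$ to $F_{i-1}=0$.

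(b) For a coherent sheaf $\cG$ on $\PP^d$, Beilinson's spectral sequence \cite{Bei} has $E_1^{-j,i}=H^i(\cG(-j))\otimes\Omega^j(j)$ and converges to $\cG$ in total degree zero. It gives a functorial filtration $F_0\subseteq\dots\subseteq F_d=\cG$, where $F_0$ is the subsheaf generated by global sections and $F_p/F_{p-1}$ is a subquotient of $H^p(\cG(-p))\otimes\Omega^p(p)$. Apply this to the sheaves $\pi_*\OO_X(m_pL)$. As before $\sigma_p$ maps $F_p$ into $F_{p-1}$. So $\sigma$ maps $\pi_*\OO_X(mL)$ into the $\OO_{\PP^d}$-submodule of $\pi_*\OO_X(m'L)$ generated by $H^0(m'L)$. Since $\pi$ is finite, $\sigma\cdot\OO_X(mL)$ lies in the $\OO_X$-submodule of $\OO_X(m'L)$ generated by $H^0(m'L)$, which is the assertion.
\end{proof}

We now construct chains. As $L$ is big, we can fix an integer $e>0$ and a non-zero section $u\in H^0(eL-dA)$.

\begin{lem}\label{step}
If $h^p((m+k)L)<h^0(kL)$, then some non-zero section of $(2k+e)L$ kills $H^p(mL-jA)$ for all $0\le j\le d$.
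\end{lem}

\begin{proof}
By Lemma \ref{square} there is a non-zero $f\in H^0(kL)$ whose square kills $H^p(mL)$. Let $h$ be a non-zero section of $A$. Then $f^2h^du$ has the required property, because $h^j$ maps $H^p(mL-jA)$ into $H^p(mL)$.
\end{proof}

Set
\[
\eps_q(L)\ =\ \sum_{p>q}\left(\frac{\hh^p(L)}{\vol(L)}\right)^{1/d}.
\]

\begin{prop}\label{exist}
Assume that $\eps=\eps_q(L)<1$, and let $\lambda>\frac{1+\eps}{1-\eps}$. Then for every sufficiently large $m$ there is a $q$-chain from $m$ to some $m'\le\lambda m$.
\end{prop}

\begin{proof}
Write $\phi(x)=\frac{1+x}{1-x}$. The function $\log\phi$ is convex on $[0,1)$ and vanishes at $0$, so $\phi(x)\phi(y)\le\phi(x+y)$ when $x,y\ge0$ and $x+y<1$. We can therefore choose numbers $\eta_p$, for $q<p\le d$, with
\[
\big(\hh^p(L)/\vol(L)\big)^{1/d}<\eta_p<1\qquad\text{and}\qquad\prod_p\phi(\eta_p)<\lambda .
\]
Put $m_d=m$. Given $m_p$, let $k=\lceil m_p\eta_p/(1-\eta_p)\rceil$, so that $k\ge\eta_p(m_p+k)$. Since the volume is a limit, as $m\to\infty$ we have
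\[
\frac{h^0(kL)}{(m_p+k)^d/d!}\ \ge\ \eta_p^d\vol(L)-o(1),
\qquad
\frac{h^p((m_p+k)L)}{(m_p+k)^d/d!}\ \le\ \hh^p(L)+o(1).
\]
So for $m\gg0$ Lemma \ref{step} provides $\sigma_p$, with $m_{p-1}=m_p+2k+e=\phi(\eta_p)m_p+O(1)$. At the end $m_q=m\prod_p\phi(\eta_p)+O(1)\le\lambda m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Since $L$ is big and $v$ is divisorial, $0\le a\le b$ and $0<b<\infty$. We must show that $\eps=\eps_0(L)\ge a/(2b-a)$, so we may assume that $\eps<1$. Take $\lambda>\frac{1+\eps}{1-\eps}$, and let $\sigma$ be the product of a $0$-chain from some $m>0$ to $m'\le\lambda m$. By Lemma \ref{chain}(b) and the definitions of $a$ and $b$,
\[
m'a\ \le\ v(\dv\sigma)\ \le\ (m'-m)\,b .
\]
Thus $a/b\le1-1/\lambda$. Letting $\lambda$ decrease, we find $a/b\le2\eps/(1+\eps)$, which is the required inequality.
\end{proof}

\section{From annihilation to vanishing}

The aim of this section is to reverse the trivial inequality $\ann_q\le\van_q$, up to a constant. No bigness is involved.

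\begin{thm}\label{van}
Let $\Lambda$ be a finitely generated group of divisors on $X$. There is a constant $C=C(X,A,\Lambda)\ge1$ such that
\[
\van_q(M)\ \le\ C\cdot\big(\ann_q(M)+1\big)
\]
for all $M\in\Lambda$ and all $q\ge0$.
\end{thm}

We may fix $q<d$ and suppose that $A\in\Lambda$. Assume to begin with that $X$ is smooth. We adapt the familiar fact that the annihilator of a $D$-module is stable under differential operators. Compare \cite{Lyu} for the use of such operators on local cohomology, and \cite{EKL} for the differentiation of sections in questions of positivity.

Let $K$ be the function field of $X$, and let $x_1,\dots,x_d$ be \'etale coordinates on an open set $U\subseteq X$. There is a unique homomorphism of $\Bbbk$-algebras
\[
T\colon K\lra K[[z_1,\dots,z_d]],\qquad T(f)=\sum_\gamma D^\gamma(f)\,z^\gamma,
\]
with $D^0=\mathrm{id}$ and $T(x_j)=x_j+z_j$. The $D^\gamma$ are the Hasse derivatives; in characteristic zero $D^\gamma=\partial^\gamma/\gamma!$. They preserve $\OO_U$, they satisfy $D^\beta D^\gamma=\binom{\beta+\gamma}{\gamma}D^{\beta+\gamma}$, and the values of the $D^\gamma f$ at a point of $U$ are the Taylor coefficients of $f$ there \cite[16.11]{EGA}. For $g,f\in K$ one has
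\begin{equation}\label{leib}
D^\alpha(g)\cdot f\ =\ \sum_{\beta+\gamma=\alpha}(-1)^{|\gamma|}\,D^\beta\big(g\cdot D^\gamma f\big).
\end{equation}
Indeed, by the Leibniz rule the coefficient of $D^\mu(g)D^{\alpha-\mu}(f)$ on the right is $\sum_\gamma(-1)^{|\gamma|}\binom{\alpha-\mu}{\gamma}$, which vanishes unless $\mu=\alpha$.

We need to know that the poles created by $D^\gamma$ grow linearly in $|\gamma|$. This is clear in characteristic zero. In general it is a form of Eisenstein's theorem on algebraic power series.

\begin{lem}\label{poles}
For each prime divisor $E\subset X$ there is an integer $N$ such that $\ord_E(D^\gamma f)\ge\ord_E(f)-N|\gamma|$ for all $f\in K$ and all $\gamma$.
\end{lem}

\begin{proof}
Let $R=\OO_{X,E}$, with uniformizer $\varpi$. Put $R_N=R[[z/\varpi^N]]\subset K[[z]]$, and let $\mathfrak n_N\subset R_N$ be the ideal of series without constant term. We must find $N$ such that $T(f)/f\in R_N$ for all $f\ne0$.

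We first show that any given $f\in K$ satisfies $y:=T(f)-f\in\mathfrak n_N$ for $N\gg0$. Since $K$ is finite and separable over $\Bbbk(x)$, there is a polynomial $P(x,Y)$ with $P(x,f)=0\ne P_Y(x,f)$. Expanding $P(x+z,f+y)=0$ gives a finite relation
\[
y=\sum c_{\gamma,j}\,z^\gamma y^j\qquad(c_{\gamma,j}\in K)
\]
in which every term has $\gamma\ne0$ or $j\ge2$. Substitute $z=\varpi^{2N}z'$ and $y=\varpi^Ny'$. This multiplies $c_{\gamma,j}$ by $\varpi^{N(2|\gamma|+j-1)}$, so for $N\gg0$ the new coefficients lie in $R$. As $y'$ has no constant term, the relation expresses each homogeneous part of $y'$ in terms of those of lower degree. Hence $y'\in R[[z']]$ and $y\in\mathfrak n_{2N}$.

Now $R$ is a localization of a finitely generated algebra $S$. By the previous paragraph and the inclusion $\varpi^{-1}\mathfrak n_N\subseteq\mathfrak n_{N+1}$, we can choose $N$ with $T(S)\subseteq R_N$ and $T(\varpi)/\varpi\in1+\mathfrak n_N$. An element of $R_N$ is invertible if its constant term is a unit of $R$. Therefore $T(R)\subseteq R_N$, and $T(f)/f$ is a unit of $R_N$ when $f\in R^*$ or $f=\varpi$. These elements generate $K^*$.
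\end{proof}

Given $M$, let $I_\ell\subseteq H^0(\ell A)$ be the space of sections that kill $H^i(M+nA)$ for all $i>q$ and $n\ge0$. The $I_\ell$ form an ideal in the section ring of $A$.

\begin{lem}\label{free}
Assume that $X$ is smooth. There is an integer $C_1>0$, independent of $M\in\Lambda$ and $\ell\ge1$, such that if $I_\ell\ne0$ then $I_{C_1\ell}$ has no base points.
\end{lem}

\begin{proof}
Cover $X$ by finitely many open sets $U=X\smallsetminus B$, with $B\in|cA|$ for some $c>0$, such that $U$ carries \'etale coordinates and every divisor in $\Lambda$ is principal on $U$. By Lemma \ref{poles}, after replacing $B$ by a multiple we may assume that $D^\gamma$ defines a $\Bbbk$-linear map
\[
D^\gamma\colon\OO_X(N)\lra\OO_X(N+|\gamma|B)
\]
of subsheaves of the constant sheaf $K$, for every $\gamma$ and every divisor $N$ supported on $B$. These choices do not depend on $M$ or $\ell$. Being maps of abelian sheaves, the $D^\gamma$ act on cohomology.

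Fix one of the sets $U$, and replace $M$ and $A$ by linearly equivalent divisors supported on $B$. A non-zero $g\in I_\ell$ is then a regular function on $U$. Put $\mu=\ell\cdot(A^d)$. For $|\beta|+|\gamma|\le\mu$ and $N=M+nA$ with $n\ge0$, consider the composition
\[
\OO_X(N)\xrightarrow{D^\gamma}\OO_X(N+|\gamma|B)\xrightarrow{\ g\ }\OO_X(N+|\gamma|B+\ell A)\xrightarrow{D^\beta}\OO_X(N+\mu B+\ell A).
\]
Since $B\sim cA$ and $g\in I_\ell$, the middle arrow is zero on $H^i$ for $i>q$. By \eqref{leib}, for each $|\alpha|\le\mu$ the section $D^\alpha g\in H^0(\ell A+\mu B)$ therefore kills $H^i(M+nA)$. In other words, it defines an element of $I_{\ell+c\mu}$.

A divisor in $|\ell A|$ has multiplicity at most $\mu$ at any point. So the $D^\alpha g$ with $|\alpha|\le\mu$ have no common zero on $U$. Since $|A|$ is free, we can take $C_1=1+(A^d)\max c$, the maximum being over the sets of the cover.
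\end{proof}

\begin{proof}[Proof of Theorem \ref{van} when $X$ is smooth]
Put $e=C_1(\ann_q(M)+1)$. By Lemma \ref{free} there are $s_0,\dots,s_d\in I_e$ with no common zero. We show by descending induction on $i$, for $q<i\le d+1$, that
\[
H^i(M+nA)=0\quad\text{for } n\ge(d+1-i)(d+1)e .
\]
This is trivial for $i=d+1$. Let $i\le d$, and take $n$ in the stated range. The Koszul complex of $s_0,\dots,s_d$ is a resolution $\cE_\bullet\to\OO_X(M+nA)$ of length $d$, in which $\cE_j$ is a sum of copies of $\OO_X(M+(n-(j+1)e)A)$. By induction $H^{i+j}(\cE_j)=0$ for $j\ge1$, so $H^i(\cE_0)\to H^i(M+nA)$ is surjective. But this map is given by the $s_j\in I_e$, and $n\ge e$, so it is zero. This completes the induction, and shows that $\van_q(M)\le d(d+1)e$.
\end{proof}

To treat singular varieties we descend the estimate from an alteration. The d\'evissage below is modelled on the usual one for finite surjections (cf.\ \cite[Proposition 2.3]{Ott}).

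\begin{lem}\label{descent}
Let $f\colon Y\to X$ be a surjective morphism from a projective variety of dimension $d$, and compute $\van_q$ on $Y$ with respect to a very ample divisor $G$. For each coherent sheaf $\cF$ on $X$ there is a constant $C_\cF$ such that
\[
\van_q\big(\cF\otimes\OO_X(M)\big)\ \le\ C_\cF\cdot\big(\van_q(f^*M)+1\big)
\]
for all divisors $M$ on $X$.
\end{lem}

\begin{proof}
Call $\cF$ \emph{good} if such a constant exists. Twists, extensions and direct summands of good sheaves are good. By \ref{bdd}(i), if $Z\subseteq X$ is a closed subscheme with $\OO_Z$ good, then every coherent $\OO_Z$-module is good. We argue by induction on the dimension of the support, the case of dimension zero being trivial. Any coherent sheaf has a finite filtration whose quotients are modules over subvarieties of its support. So it suffices to prove that $\OO_V$ is good, where $V\subseteq X$ is a subvariety and all sheaves with support of dimension $<\dim V$ are good.

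Choose a subvariety $W\subseteq Y$ mapping generically finitely onto $V$. Let $G'$ be a positive multiple of $G$ such that $R^if_*\OO_W(\nu G')=0$ for $i>0$ and $\nu\ge1$. As $f_*\OO_W(-G')\ne0$, the line bundle $\OO_W(bf^*A-G')$ has a non-zero section for some $b>0$. Let $E\subset W$ be its zero scheme, and let $Z$ be the scheme-theoretic image of $E$ in $X$, so that $\dim Z<\dim V$. For $\nu\ge1$ the sheaves $\cA_\nu=f_*\OO_W(\nu G')$ and $\cB_\nu=f_*\OO_E(\nu G')$ fit into exact sequences
\begin{equation}\label{AB}
0\lra\cA_{\nu+1}(-b)\lra\cA_\nu\lra\cB_\nu\lra0 .
\end{equation}

Write $\rho=\van_q(f^*M)$, and let $i>q$. The $\cB_\nu$ are $\OO_Z$-modules, and by Serre vanishing on $E$ they are $0$-regular for $\nu\gg0$. Since $\OO_Z$ is good, \ref{bdd}(i) gives an integer $C_2>0$, independent of $\nu$ and $M$, with $\van_q(\cB_\nu\otimes\OO_X(M))\le C_2(\rho+1)$. Hence by \eqref{AB} the map
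\begin{equation}\label{onto}
H^i\big(\cA_{\nu+1}\otimes\OO_X(M+(n-b)A)\big)\lra H^i\big(\cA_\nu\otimes\OO_X(M+nA)\big)
\end{equation}
is surjective for $n\ge C_2(\rho+1)$.

On the other hand, by Fujita's theorem the sheaves $\OO_W(nf^*A)$, $n\ge0$, have bounded regularity on $Y$. So \ref{bdd}(i) gives an integer $j$, independent of $M$, such that
\[
H^i\big(X,\cA_\nu\otimes\OO_X(M+nA)\big)=H^i\big(Y,\OO_W(nf^*A+f^*M+\nu G')\big)=0
\]
for $n\ge0$ and $\nu>\rho+j$. Composing $\rho+j$ of the surjections \eqref{onto}, we conclude that
\[
\van_q\big(\cA_1\otimes\OO_X(M)\big)\ \le\ C_2(\rho+1)+b(\rho+j).
\]
Thus $\cA_1$ is good. It is a torsion-free $\OO_V$-module of some rank $s>0$, so for $l\gg0$ it embeds in $\OO_V(l)^{\oplus s}$ with cokernel supported in dimension $<\dim V$. It follows that $\OO_V(l)^{\oplus s}$ is good, and hence so is $\OO_V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van} in general]
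By \cite{dJ} there is a generically finite surjection $f\colon Y\to X$ with $Y$ a smooth projective variety. Choose a very ample $G$ on $Y$ such that $G-f^*A$ has a non-zero section $u$, and $R^if_*\OO_Y(\nu G)=0$ for $i>0$ and $\nu\ge1$. The sheaves $f_*\OO_Y(\nu G)$, $\nu\ge1$, have bounded regularity, since they are $0$-regular for $\nu\gg0$. Let $j_0$ be the corresponding integer from \ref{bdd}.

Let $M\in\Lambda$ and $\ell=\ann_q(M)$, and let $g\in H^0(\ell A)$ be a section as in the definition of $\ann_q(M)$. By \ref{bdd}(ii), $g^d$ kills
\[
H^i\big(X,f_*\OO_Y(\nu G)\otimes\OO_X(M+j_0A)\big)=H^i\big(Y,f^*(M+j_0A)+\nu G\big)
\]
for $i>q$ and $\nu\ge1$. Put $M'=f^*(M+j_0A)+G$. The non-zero section $u^{d\ell}f^*g^d$ of $d\ell G$ shows that $\ann_q(M')\le d\ell$ on $(Y,G)$. As $M$ varies, $M'$ stays in a fixed finitely generated group. So the smooth case gives $\van_q(M')\le C_3(\ell+1)$, with $C_3$ independent of $M$. The divisors $f^*M$ and $M'$ differ by a fixed divisor, so by \ref{bdd}(i) a bound of the same form holds for $\van_q(f^*M)$. It remains to apply Lemma \ref{descent} with $\cF=\OO_X$.
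\end{proof}

\section{A characterization of nef divisors}

We now combine the results of the previous two sections. Fix a finitely generated group $\Lambda$ of divisors, and let $C$ be the constant of Theorem \ref{van}. Let $L\in\Lambda$ be big, and let $w$ be a positive integer such that $wA-L$ has a non-zero section $s$. If $\sigma$ is the product of a $q$-chain from $m$ to $m'$, then $\sigma s^{m'-m}$ is a non-zero section of $w(m'-m)A$. Lemma \ref{chain}(a) shows that $\ann_q(mL)\le w(m'-m)$, and therefore
\begin{equation}\label{key}
\van_q(mL)\ \le\ C\cdot\big(w(m'-m)+1\big).
\end{equation}
This leads to our main estimate, which is valid in every characteristic.

\begin{thm}\label{main}
In this situation, assume that $\eps=\eps_q(L)\le\frac12$. Then $L+tA$ is $q$-ample for every rational number $t>4Cw\eps$.
\end{thm}

\begin{proof}
Choose $\theta$ with $4\eps<\theta<t/(Cw)$. Then $\frac{1+\eps}{1-\eps}\le1+4\eps<1+\theta$. So Proposition \ref{exist} and \eqref{key} give $\van_q(mL)\le C(w\theta m+1)$ for $m\gg0$. If $\cF$ is any coherent sheaf, it follows from \ref{bdd}(i) that $\van_q(\cF\otimes\OO_X(mL))\le tm$ for $m\gg0$. Hence $H^i(\cF\otimes\OO_X(m(L+tA)))=0$ for $i>q$ and all large $m$ with $mt\in\Z$.
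\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\Lambda$ be generated by divisors $L_1,\dots,L_\rho$ whose classes form a basis of $N^1(X)_\R$. All norms being equivalent, we may take $\|\sum c_jL_j\|=\sum|c_j|$. Choose an integer $w_0>0$ such that each $w_0A\pm L_j$ has a non-zero section. Then $w_0\|L\|A-L$ has a non-zero section for every $L\in\Lambda$.

There is nothing to prove unless $\xi$ is big. Both sides of the inequality are continuous and homogeneous of degree $d$, so we may assume that $\xi$ is the class of a big divisor $L\in\Lambda$. Put $\eps=\eps_q(L)$. If $\eps\le\frac12$, then Theorem \ref{main} gives
\[
\dist(L,\Amp_q)\ \le\ 4Cw_0\|A\|\cdot\eps\,\|L\| .
\]
If $\eps>\frac12$, then $\dist(L,\Amp_q)\le\|L\|\le2\eps\|L\|$. The required inequality follows in both cases, because
\[
\eps^d\cdot\vol(L)\ \le\ d^d\sum_{i>q}\hh^i(L).
\]
For the last assertion of the theorem, combine the inequality with \ref{tot}(ii).
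\end{proof}

Over $\C$, the top non-vanishing degree has maximal growth along the full sequence of multiples.

\begin{prop}\label{liminf}
Let $L$ be a big divisor on a complex projective variety, and let $q$ be the least integer with $[L]\in\overline{\Amp}_q$. Then $\liminf_{n\to\infty}h^q(nL)/n^d>0$.
\end{prop}

\begin{proof}
For $q=0$ this holds because the volume is a limit. Suppose that $q\ge1$ and that $h^q(nL)=o(n^d)$ along an infinite sequence of integers $n$. Fix $0<\theta<\frac12$. For large $n$ in the sequence, put $m=\lfloor(1-\theta)n\rfloor$. Since $\eps_q(L)=0$, Proposition \ref{exist} gives a $q$-chain from $m$ to some $m'\le(1-\theta/2)n$. Then $k=n-m'\ge\theta n/2$, and so
\[
h^q\big((m'+k)L\big)=h^q(nL)<h^0(kL).
\]
By Lemma \ref{step} the chain extends to a $(q-1)$-chain from $m$ to $m''=m'+2k+e$. Here $m''-m\le2(n-m)+e\le5\theta m$ when $n$ is large. Now \eqref{key} and \ref{tot}(ii),(iii) show that $L+6Cw\theta A\in\Amp_{q-1}$. As $\theta$ was arbitrary, $[L]\in\overline{\Amp}_{q-1}$, contrary to the choice of $q$.
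\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $L$ is nef then $\hh^i(L)=0$ for $i>0$, by \ref{conv}. Conversely, assume this vanishing. Then $\vol(L)=(L^d)$ by Riemann--Roch, so $L$ is big under either hypothesis. Theorem \ref{main}, with $q=0$ and $\eps=0$, shows that $L+tA$ is ample for all rational $t>0$. Hence $L$ is nef.

Finally, let $\Bbbk=\C$ and suppose that $L$ is not nef. If $L$ is big, the last assertion follows from Proposition \ref{liminf}. Otherwise $h^0(mL)=o(m^d)$ and $(L^d)\ne0$, and it follows from the inequality $\sum_{i>0}h^i(mL)\ge|\chi(mL)|-h^0(mL)$.
\end{proof}

\begin{rmk}\label{KV}
Twisting by a fixed divisor changes $h^i(mL)$ by $O(m^{d-1})$. So Theorem \ref{A} yields the following converse to Kawamata--Viehweg vanishing. Let $X$ be a smooth complex projective variety, and assume that $(L^d)\ne0$. If there are infinitely many $m>0$ such that $H^i(K_X+mL)=0$ for all $i>0$, then $L$ is nef and big.
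\end{rmk}

\section{Ample perturbations and examples}

In this section $\Bbbk=\C$. We first follow the cohomology of an arbitrary divisor $L$ along the whole line $L-tA$. By \ref{tot}(ii) there are thresholds $t_0\le t_1\le\dots\le t_d=\infty$ such that
\[
L-tA\in\Amp_j\quad\Longleftrightarrow\quad t<t_j .
\]

\begin{prop}\label{line}
There is a constant $c=c(L,A)>0$ with the following property. If $1\le q\le d$ and $t\in(t_{q-1},t_q)$ is rational, then
\[
h^q\big(m(L-tA)\big)\ \ge\ c\cdot\min\{t-t_{q-1},\,t_q-t\}^d\cdot m^d
\]
for all sufficiently large $m$ with $mt\in\Z$.
\end{prop}

\begin{proof}
Let $C\ge1$ be the constant of Theorem \ref{van} for the group generated by $L$ and $A$. Write $\tau$ for the minimum in the statement, and choose a rational $\delta$ with $\tau/2\le\delta<\tau$. Then $L-(t+\delta)A$ is $q$-ample, while $L-(t-\delta)A$ is not $(q-1)$-ample. Put
\[
N=m(L-tA),\qquad k=\lfloor\delta m/(4C)\rfloor,\qquad M=N-kA .
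\]

We claim that for $m\gg0$,
\begin{equation}\label{above}
H^i(M+nA)=0\quad\text{for all } i>q,\ n\ge-d .
\end{equation}
Let $e$ be a common denominator of $t$ and $\delta$, put $P=e(L-(t+\delta)A)$, and write $m=em_1+m_0$ with $0\le m_0<e$. Since $P$ is $q$-ample, $H^i(m_1P+m_0L-jA)=0$ for $i>q$, $0\le j\le d$ and $m\gg0$. By \eqref{lin}, $H^i(m_1P+m_0L+n'A)=0$ for all $i>q$ and $n'\ge0$. But $M+nA$ has this form, with $n'=\delta m-k+n-m_0(t+\delta)$, and this is positive for $n\ge-d$ and $m\gg0$. The claim follows.

Suppose now that $h^q(N)<h^0(kA)$. By Lemma \ref{square}, a non-zero section $g$ of $2kA$ kills $H^q(M)$. By \eqref{lin} and \eqref{above}, the map $H^q(M)^{\oplus b_0}\to H^q(M+nA)$ is surjective for each $n\ge0$. So $g$ kills $H^q(M+nA)$ as well, and the higher groups vanish. Thus $\ann_{q-1}(M)\le2k$, and Theorem \ref{van} gives
\[
\van_{q-1}(N)\ \le\ \van_{q-1}(M)\ \le\ C(2k+1)\ \le\ \tfrac12\delta m+C .
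\]
If $m$ is large, \ref{tot}(ii),(iii) then imply that $N+\delta mA=m(L-(t-\delta)A)$ is $(q-1)$-ample, which is false. Therefore, for all large $m$,
\[
h^q(N)\ \ge\ h^0(kA)\ \ge\ \binom{k+d}{d}\ \ge\ \frac1{d!}\Big(\frac{\tau m}{8C}\Big)^d. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
By the choice of $q$ we have $t_{q-1}\le0<t_q$. For $0<t\le t_q/2$ the minimum in Proposition \ref{line} is at least $t$, which gives the first assertion. Since $t_0\le0$, any real $t>0$ other than $t_1,\dots,t_{d-1}$ lies in some interval $(t_{j-1},t_j)$ with $j\ge1$. Then $\hh^j(L-tA)>0$ by the proposition and continuity.
\end{proof}

We conclude with examples showing that the theorems are sharp.

\begin{eg}[The factor in Theorem \ref{C}]
Fix integers $0<u<w$, and put $x=u/w$. For $r\ge1$ and $s\ge0$ with $r+s=d-1$, consider the bundle of one-dimensional quotients
\[
X=\PP\big(\OO(-u,0)\oplus\OO(w-u,w)\big)\lra\PP^r\times\PP^s,
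\]
and let $L$ be the tautological divisor. Then
\[
H^i(mL)=\bigoplus_{j=0}^mH^i\big(\PP^r\times\PP^s,\OO(jw-mu,\,jw)\big).
\]
Let $F\subset X$ be the divisor corresponding to the quotient $\OO(-u,0)$. Non-zero sections in the $j$-th summand vanish to order $j$ along $F$, so for $v=\ord_F$ we have $a=x$ and $b=1$. The only non-zero $\hh^i(L)$ with $i>0$ is
\[
\hh^r(L)=w^{d-1}\frac{d!}{r!\,s!}\int_0^x(x-t)^rt^s\,dt=w^{d-1}x^d,
\]
while
\[
\vol(L)=w^{d-1}V_r,\qquad V_r=d\binom{d-1}{r}\int_x^1(t-x)^rt^{d-1-r}\,dt .
\]
Now $V_0\le1$, and
\[
\sum_{r=0}^{d-1}V_r=d\int_x^1(2t-x)^{d-1}dt=\frac{(2-x)^d-x^d}{2}.
\]
So one can choose $r=r(d)\ge1$ such that $V_r^{1/d}\to2-x$ as $d\to\infty$. For this choice $(\hh^r(L)/\vol(L))^{1/d}$ tends to $x/(2-x)=a/(2b-a)$.
\end{eg}

\begin{eg}[The exponents in Theorems \ref{B} and \ref{D}]\label{exp}
Let $Y$ be the blow-up of a point of $\PP^n$, $n\ge2$, with exceptional divisor $E$ and hyperplane class $H$. For $s,u>0$ one has
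\[
\hh^0(sH+uE)=s^n,\qquad\hh^{n-1}(sH+uE)=u^n,
\]
and the other $\hh^i$ vanish. This class is anti-ample on $E\cong\PP^{n-1}$, so it is not $(n-2)$-ample.

First take $X=Y$ and $\xi=H+uE$ with $u\to0$. For $q\le d-2$, the left side in Theorem \ref{B} equals $u^d$, the volume is $1$, and the distance is of order $u$. So the exponent $d$ cannot be lowered. Taking $L=H$ and $A=2H-E$, one sees in the same way that $t^d$ is the right order in Theorem \ref{D}.

Next take $X=Y\times\PP^1$ and $\xi=(H+E,\,u)$. By the K\"unneth formula $\vol(\xi)=\hh^{d-2}(\xi)=d\cdot u$, and the other $\hh^i$ vanish. For $q\le d-3$, the distance from $\xi$ to $\Amp_q$ stays bounded away from zero as $u\to0$. So $\vol(\xi)$ cannot be replaced by a lower power of itself.
\end{eg}

\begin{eg}[The hypotheses]
For $u=0$, the last class in Example \ref{exp} is effective and not nef, and all of its $\hh^i$ vanish. So ``big'' cannot be replaced by ``effective'' in Theorem \ref{A}.

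On $(\PP^1)^d$, take $L=\OO(0,1,\dots,d-1)$ and $A=\OO(1,\dots,1)$. All the $\hh^i(L-tA)$ vanish for $t=1,\dots,d-1$, so the number of exceptions allowed in Theorem \ref{D} is attained.

Finally, for $q\ge1$ the condition $(L^d)\ne0$ is not a substitute for bigness. Let $\mu\colon X\to\PP^2\times\PP^1$ be the blow-up of a point $p$, with exceptional divisor $E$, and let $L=\mu^*\OO(-1,0)-E$. Then $H^i(mL)=H^i(\OO(-m,0)\otimes\mathfrak m_p^m)$. Hence $\hh^1(L)=1$, the other $\hh^i(L)$ vanish, and $(L^3)=-1$. But $L$ is anti-ample on a general plane $\PP^2\times\{y\}$, so $[L]\notin\overline{\Amp}_1$.
\end{eg}

\begin{rmk}
We have not determined the best factor in Theorem \ref{C} for a fixed dimension $d$. Nor do we know whether the last assertion of Theorem \ref{A} holds in positive characteristic, since its proof uses \ref{tot}(iii).
\end{rmk}

\end{document}
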